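\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,enumerate,fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\EE}{\mathbb E}
\newcommand{\dd}{\mathbf d}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fm}{\mathfrak m}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Tr}{\operatorname{Tr}}
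\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\rep}{\operatorname{rep}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{The Paulsen problem for quivers, tensors, and moment maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The equations defining equal-norm Parseval frames are moment map equations, and the Paulsen problem asks how far an approximate solution can be from an exact one. We study this question for linear actions of real and complex reductive groups. Under an explicit inequality between weights and roots, we bound the squared distance to a prescribed level of the moment map linearly in the error (Theorem \ref{thm-main}).

We deduce Paulsen-type bounds that are free of the dimensions. They hold for arbitrary quivers when the dimension vector is uniformly inside Kac's fundamental region (Theorem \ref{thm-quiver}), and for tensors of any order under the analogous condition (Theorem \ref{thm-tensor}). For example, apart from three small formats, a unit tensor in $(\CC^d)^{\otimes r}$, $r\geq 3$, whose marginals have relative errors summing to $\eps$ is within squared distance $C\eps$ of a locally maximally entangled state, with $C$ an absolute constant. The linear rate is optimal, and the threshold on the dimensions cannot be raised.
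\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
Vectors $x_1,\dots,x_n\in\RR^d$ form an equal-norm Parseval frame if $\sum_i x_ix_i^T=I_d$ and $\|x_i\|^2=d/n$ for all $i$. Suppose these equations hold only up to a factor $1\pm\eps$. The Paulsen problem asks how far the vectors must be moved to make them exact. Early results are in \cite{BC10,CC13}, and the squared distance can be of order $\eps d$. Kwok, Lau, Lee, and Ramachandran \cite{KLLR18} proved the bound $O(\eps d^{13/2})$, the first one independent of $n$. They also treated a version for tuples of operators, with bounds polynomial in the dimensions. Hamilton and Moitra \cite{HM19} obtained $O(\eps d^2)$ using radial isotropy. Ramachandran \cite{Ram21} reached the order $\eps d$ in large ranges of the parameters, and the bound $3\eps d$ for complex frames was recently obtained in \cite{Opt26}.

Chindris and Ismaeel \cite{CI21} placed the problem in quiver invariant theory. A frame of matrices is a representation of a star-shaped quiver, and the frame equations say that this representation is \emph{critical} in the sense of King \cite{Kin94}. They proved a radial isotropy theorem for all acyclic quivers, and the Paulsen bound $46\eps d^2$ for matrix frames. Their point of view raises a broader question: for which quivers, and more generally for which group actions, is an approximate solution of the moment map equations close to an exact one, uniformly in the dimensions?

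Tensors are a basic test case. A unit tensor is \emph{locally maximally entangled} if all of its marginals are scalar matrices, and the formats in which such tensors exist are known \cite{BLRV19}. The three settings correspond as follows.

\begin{center}
\small
\begin{tabular}{|l||l||l|}
\hline
\emph{\textbf{Frames}} & \emph{\textbf{Quivers}} & \emph{\textbf{Tensors}}\\
\hline\hline
Frame operator and norms & Moment map & Marginals\\
\hline
Equal-norm Parseval & Critical & Locally maximally entangled\\
\hline
Redundancy $n\geq 2d$ & Fundamental region & $\max\{2\max_j d_j^2,\sum_j d_j^2\}\leq\prod_j d_j$\\
\hline
\end{tabular}
\end{center}

The arguments of \cite{HM19,CI21} use the fact that the acting group has just one non-abelian factor. For tensors there is a further obstacle. A $d\times d\times d$ tensor can have marginals exponentially close to scalar and still lie in the null cone \cite{FR21}, so that no change of bases balances it. We do not know of an earlier Paulsen-type bound for tensors, or for general quivers, that is independent of the dimensions. The purpose of this paper is to prove such bounds, as consequences of one theorem on moment maps.

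\subsection{Our results}
Throughout, $\FF$ is $\RR$ or $\CC$. We write $\|\cdot\|$ for the Euclidean norm of a vector or tensor and for the operator norm of a matrix, and $\|\cdot\|_F$ for the Frobenius norm. The letters $C,C_1,C_2,\dots$ denote absolute constants, and $C$ may change from line to line. We fix $0<\eta\leq1$.

Let $Q=(Q_0,Q_1,t,h)$ be a connected quiver with at least one arrow. Loops and oriented cycles are allowed. For $\dd\in\ZZ_{>0}^{Q_0}$, let $\rep(Q,\dd)=\prod_{a\in Q_1}\FF^{\dd(ha)\times\dd(ta)}$, and put
$$
D=\sum_{a\in Q_1}\dd(ta)\dd(ha),\qquad \nu(x)=\sum_{ta=x}\dd(ha)+\sum_{ha=x}\dd(ta).
$$
Kac's \emph{fundamental region} \cite{Kac80} is given by the inequalities $2\dd(x)\leq\nu(x)$, $x\in Q_0$. For $V\in\rep(Q,\dd)$, set
$$
\mu_x(V)=\sum_{ta=x}V(a)^*V(a)-\sum_{ha=x}V(a)V(a)^*.
$$
Given a weight $\sigma\in\RR^{Q_0}$, we call $V$ \emph{$\sigma$-critical} if $\mu_x(V)=\sigma(x)I$ for all $x$. This forces $\sum_x\sigma(x)\dd(x)=0$, and every weight with this property has the form
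$$
\sigma_\phi(x)=\sum_{ta=x}\phi(a)\dd(ha)-\sum_{ha=x}\phi(a)\dd(ta)\qquad\text{with }\phi\in\RR^{Q_1}.
$$
The choice $\phi\equiv1$ gives Schofield's canonical weight \cite{Sch92}. Finally, the \emph{conductance} of $(Q,\dd)$ is the largest $\gamma\in(0,1]$ such that
\begin{equation}\label{eq-conductance}
\sum_{a\in Q_1}\dd(ta)\dd(ha)\,|m_{ta}-m_{ha}|\geq\gamma\min_{c\in\RR}\sum_{x\in Q_0}\dd(x)\nu(x)\,|m_x-c|,\quad\forall m\in\RR^{Q_0}.
\end{equation}
If some vertex meets every arrow, then $\gamma=1$. This is the case for subspace quivers, generalized Kronecker quivers, and quivers with one vertex.

\begin{theorem}[\textbf{The Paulsen problem for quivers}]\label{thm-quiver}
Assume that
\begin{equation}\label{eq-hyp-quiver}
\frac{2\dd(x)}{\nu(x)}+|\phi(a)-1|\leq1-\eta,\quad\forall x\in Q_0,\ a\in Q_1.
\end{equation}
Let $V\in\rep(Q,\dd)$ satisfy $\|\mu_x(V)-\sigma_\phi(x)I\|\leq\eps\,\nu(x)$ for all $x\in Q_0$. Then there is a $\sigma_\phi$-critical $W\in\rep(Q,\dd)$ with
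$$
\|V-W\|_F^2\leq\frac{C\log(2/\eta)}{\eta\gamma}\;\eps\,\bigl(D+\|V\|_F^2\bigr).
$$
\end{theorem}

For bipartite quivers, $\|V\|_F^2\leq(2+\eps)D$, and critical representations are rescaled geometric Brascamp--Lieb quiver data (see \cite{CI21}). The simplest example is a frame of $n$ matrices of size $d\times k$. Here $Q$ has one source, $n$ one-dimensional sinks, and $k$ arrows to each sink. We take $\phi\equiv1$ and multiply the frame by $\sqrt{nk}$. If $nk\geq3d$ and $dk\geq3$, then \eqref{eq-hyp-quiver} holds with $\eta=1/3$. For $\eps\leq 1$, we get $C\eps d$ in place of the bound $46\eps d^2$ of \cite{CI21}.

We turn to tensors. The $j$th \emph{marginal} of a unit tensor $\psi\in\FF^{d_1}\otimes\dots\otimes\FF^{d_r}$ is the matrix $\rho_j=M_jM_j^*$, where $M_j$ is the flattening of $\psi$ with $d_j$ rows. Its spectrum, listed in decreasing order, is a probability vector.

\begin{theorem}[\textbf{The Paulsen problem for tensors}]\label{thm-tensor}
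Let $r\geq3$, let $d_1,\dots,d_r\geq2$, and put $D=d_1\cdots d_r$. Let $q_j\in\RR^{d_j}$ be decreasing probability vectors such that
\begin{equation}\label{eq-hyp-tensor}
\frac1D\max\Bigl\{2\max_jd_j^2,\ \sum_jd_j^2\Bigr\}+2\sum_j\|d_jq_j-\mathbf 1\|_\infty\leq1-\eta.
\end{equation}
Let $\psi\in\FF^{d_1}\otimes\dots\otimes\FF^{d_r}$ be a unit tensor whose marginals have spectra $p_1,\dots,p_r$, and put $\eps=\sum_jd_j\|p_j-q_j\|_\infty$. Then there is a unit tensor $\psi'$ whose marginals have spectra $q_1,\dots,q_r$ and such that
$$
\|\psi-\psi'\|^2\leq\frac{C\log(2/\eta)}{\eta}\;\eps.
$$
\end{theorem}

The constant depends neither on the $d_j$ nor on $r$. If all $d_j$ equal $d$ and the $q_j$ are uniform, then \eqref{eq-hyp-tensor} holds with $\eta=1/4$ unless $(r,d)$ is $(3,2)$, $(3,3)$, or $(4,2)$. We show in Section \ref{sec-sharp} that the linear dependence on $\eps$ is optimal. We also show that the right-hand sides of \eqref{eq-hyp-quiver} and \eqref{eq-hyp-tensor} cannot be replaced by any constant larger than $1$.

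To state the general theorem, let $E$ be a real Euclidean space of dimension $N$. Let $G\subseteq\GL(E)$ be the identity component of a real algebraic group closed under transposition. Complex reductive groups acting on Hermitian spaces are included, by forgetting the complex structure. Write $\fg=\fk\oplus\fp$ for the splitting of the Lie algebra into skew-symmetric and symmetric elements, and let $K=G\cap O(E)$. We equip $\fp$ with the inner product $\langle X,Y\rangle=\Tr(XY)$. The \emph{moment map} $\mu:E\to\fp$ is defined by
$$
\langle\mu(v),X\rangle=\langle Xv,v\rangle,\quad\forall X\in\fp.
$$
For a self-adjoint operator $A$, let $|A|$ and $A_+$ denote its absolute value and its positive part. For $X\in\fp$, define
$$
J(X)=\frac1N\Tr_E|X|\qquad\text{and}\qquad\Gamma(X)=\frac1N\bigl(\Tr_EX_+-\Tr_\fg(\ad X)_+\bigr).
$$
Thus $J$ is a norm, and $\Gamma$ compares the weights of $E$ with the roots of $G$. Closely related functions appear in the temperedness criterion of Benoist and Kobayashi \cite{BK15} and in the work of \v Spenko and Van den Bergh \cite{SVdB17}. Let $\kappa\geq1$ be the least number such that $\{X\in\fp: J(X)\leq1\}$ can be covered by at most $e^{\kappa N}$ operator norm balls of radius $1/2$ in $\fp$. In the settings of Theorems \ref{thm-quiver} and \ref{thm-tensor}, $\kappa$ is bounded by an absolute constant.

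\begin{theorem}[\textbf{The Paulsen problem for moment maps}]\label{thm-main}
Let $v\in E$ and $\tau\in\fp$ be such that $\mu(v)$ and $\tau$ lie in a common closed Weyl chamber. (This is automatic if $\tau$ is central.) Assume that, for some $\eps>0$,
\begin{equation}\label{eq-hyp-main}
\langle\tau-\mu(v),X\rangle\leq\eps\,\bigl(\Gamma(X)-\eta J(X)\bigr),\quad\forall X\in\fp.
\end{equation}
Then there is $u\in E$ with $\mu(u)\in\Ad(K)\tau$ and
$$
\|u-v\|^2\leq C\kappa\log(2\kappa/\eta)\,\eps.
$$
\end{theorem}

As in \cite{KLLR18}, we first perturb $v$ at random and then move along a $G$-orbit, controlling the distance by a capacity-type function. Two estimates make this plan work without loss in the dimension. The first uses plurisubharmonicity to show that the perturbation barely changes the capacity at the \emph{old} value of the moment map (Lemma \ref{lem-psh}). The second, which is the main new ingredient, shows that a group element $e^X$ can nearly fix the perturbed vector only if $\Gamma(X)$ is small (Lemma \ref{lem-rigid}). It holds uniformly in $v$, however large or degenerate $v$ may be.

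\section{Background on moment maps}\label{sec-background}

We use the standard structure theory of reductive groups \cite{Kna02,RS90}. The map $(k,X)\mapsto ke^X$ is a diffeomorphism $K\times\fp\to G$. Let $G_\CC\subseteq\GL(E_\CC)$ be the complexification of $G$, a connected complex algebraic group closed under adjoints. It has the analogous decomposition $G_\CC=U\exp(\fm)$, where $U$ is its unitary part and $\fm=\fp\oplus i\fk$ consists of Hermitian matrices.

Fix a maximal abelian subspace $\fa\subseteq\fp$ and a closed Weyl chamber $\cC\subseteq\fa$. Let $\fn$ be the sum of the root spaces of the roots that are nonpositive on $\cC$. The Iwasawa decomposition defines a smooth map $H:G\to\fa$ by $g\in Ke^{H(g)}\exp(\fn)$.

Let $\tau\in\cC$ have eigenvalues $c_1<\dots<c_l$ on $E$. Let $E_j$ be the sum of the eigenspaces of $c_1,\dots,c_j$, and let $\xi_j$ be a unit vector in the top exterior power of $E_j$. For $g\in\GL(E_\CC)$ and $y\in E_\CC$, define
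$$
\beta_\tau(g)=\sum_{j<l}(c_{j+1}-c_j)\log\|g\xi_j\|^2-c_l\log|\det g|^2,\qquad f_\tau(g,y)=\|gy\|^2+\beta_\tau(g).
$$
This is the Kempf--Ness function shifted by a Busemann function, a familiar device (see \cite{KLM09,BFG19}). The function $f_\tau$ is plurisubharmonic in $(g,y)$ and invariant under multiplying $g$ on the left by a unitary matrix. For Hermitian $X$, both $\|e^{tX}gy\|^2$ and $\beta_\tau(e^{tX}g)$ are convex in $t$, and
\begin{equation}\label{eq-derivative}
\frac{d}{dt}\Big|_{t=0}f_\tau(e^{tX},y)=2\langle Xy,y\rangle-2\Tr(\tau X).
\end{equation}
Each $E_j$ is stable under $\fa\oplus\fn$, and $\fn$ acts nilpotently. Hence $\log\|g\xi_j\|=\Tr(H(g)|_{E_j})$ for $g\in G$, and summation by parts gives
\begin{equation}\label{eq-iwasawa}
\beta_\tau(g)=-2\langle\tau,H(g)\rangle,\quad\forall g\in G.
\end{equation}

\begin{lemma}\label{lem-basic}
Let $\tau,\lambda\in\cC$, $y\in E$, and $X\in\fp$.
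\begin{enumerate}
\item If $g$ is a critical point of $f_\tau(\cdot,y)$ on $G$, then $\mu(gy)\in\Ad(K)\tau$.
\item We have $f_\tau(e^X,y)\geq f_\lambda(e^X,y)-2\max_{k\in K}\langle\tau-\lambda,\Ad(k)X\rangle$.
\item If $f_\tau(e^X,y)\leq f_\tau(e^{tX},y)$ for all $t\in[0,1]$, then
$$
\|e^Xy-y\|^2\leq\|y\|^2-f_\tau(e^X,y).
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Write $g=kb$ with $k\in K$ and $b\in\exp(\fa)\exp(\fn)$. Then $H(e^{tX}g)=H(e^{tk^{-1}Xk})+H(g)$. The differential of $H$ at the identity is the projection of $\fg=\fk\oplus\fa\oplus\fn$ onto $\fa$, and $\Tr(qY)=0$ for $q\in\fa$ and $Y\in\fk\oplus\fn$. Therefore
\begin{equation}\label{eq-gradient}
\frac{d}{dt}\Big|_{t=0}\langle q,H(e^{tX}g)\rangle=\langle\Ad(k)q,X\rangle,\quad\forall q\in\fa.
\end{equation}
By \eqref{eq-iwasawa}, the derivative of $f_\tau(e^{tX}g,y)$ at $t=0$ is $2\langle\mu(gy)-\Ad(k)\tau,X\rangle$, which proves (1). For (2), take $q=\tau-\lambda$ in \eqref{eq-gradient} and integrate along the curve $e^{tX}$, $0\leq t\leq1$.

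For (3), put $\Phi(t)=f_\tau(e^{tX},y)$. Then $\Phi'(1)\leq0$, so $\Phi(0)-\Phi(1)\geq\Phi(0)-\Phi(1)+\Phi'(1)$. The right-hand side is linear in $\Phi$, and it is nonnegative for convex functions. We may thus discard the contribution of $\beta_\tau$. In an orthonormal eigenbasis of $X$ with eigenvalues $x_i$, this gives
$$
\Phi(0)-\Phi(1)\geq\sum_iy_i^2\bigl(1-e^{2x_i}+2x_ie^{2x_i}\bigr)\geq\sum_iy_i^2(e^{x_i}-1)^2,
$$
because $1-e^{2x}+2xe^{2x}-(e^x-1)^2=2e^{2x}(e^{-x}-1+x)\geq0$.
\end{proof}

\section{The Paulsen problem for moment maps}\label{sec-main}

Let $B_v$ denote the closed unit ball of $E$ centered at $v$. Theorem \ref{thm-main} rests on two lemmas about the points of this ball. We state them, deduce the theorem, and then prove them.

\begin{lemma}[\textbf{Capacity survives perturbation}]\label{lem-psh}
Let $v\in E$, and suppose that $\lambda:=\mu(v)$ lies in $\cC$. The set of $y\in B_v$ such that
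\begin{equation}\label{eq-capacity}
f_\lambda(g,y)\geq\|y\|^2-C_1,\quad\forall g\in G,
\end{equation}
has volume at least $2^{-N-1}\vol(B_v)$.
\end{lemma}

\begin{lemma}[\textbf{Perturbed vectors are rigid}]\label{lem-rigid}
For every $v\in E$ there is a set $\cE\subseteq B_v$ of volume less than $2^{-N-1}\vol(B_v)$ with the following property. If $y\in B_v\setminus\cE$, if $R\geq2$ is an integer, and if $X\in\fp$ satisfies $J(X)\leq R$ and $\|e^Xy-y\|\leq R$, then
$$
\Gamma(X)\leq C_2\kappa\log R.
$$
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Replacing $v$ by $v/\sqrt\eps$ and $\tau$ by $\tau/\eps$, we may assume that $\eps=1$. Put $\lambda=\mu(v)$ and choose $\cC$ containing $\lambda$ and $\tau$. By the two lemmas, some $y\in B_v\setminus\cE$ satisfies \eqref{eq-capacity}.

Fix $T>0$, and let $X$ minimize $f_\tau(e^X,y)$ over the compact convex set $\{J\leq T\}\subseteq\fp$. We apply parts (3) and (2) of Lemma \ref{lem-basic}, and then \eqref{eq-capacity} and \eqref{eq-hyp-main}. Since $\Gamma$ and $J$ are $K$-invariant, we get
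\begin{equation}\label{eq-key}
\|e^Xy-y\|^2\leq\|y\|^2-f_\tau(e^X,y)\leq C_1+2\Gamma(X)-2\eta J(X).
\end{equation}
Let $R=\lceil J(X)+C_1+2\rceil$. As $\Gamma\leq J$, the right-hand side of \eqref{eq-key} is at most $2R\leq R^2$. So Lemma \ref{lem-rigid} applies, and \eqref{eq-key} becomes
\begin{equation}\label{eq-key2}
\|e^Xy-y\|^2+2\eta J(X)\leq C_1+2C_2\kappa\log\bigl(J(X)+C_1+3\bigr).
\end{equation}
Using $\log s\leq\sqrt s$, we conclude that $J(X)\leq C(\kappa/\eta)^2$. This bound does not depend on $T$, so we may take $T$ larger than it. Then $X$ is an interior minimizer, and $e^X$ is a critical point of $f_\tau(\cdot,y)$ on $G$.

By Lemma \ref{lem-basic}(1), the vector $u=e^Xy$ has $\mu(u)\in\Ad(K)\tau$. Substituting the bound on $J(X)$ into \eqref{eq-key2} gives $\|u-y\|^2\leq C\kappa\log(2\kappa/\eta)$. Since $\|y-v\|\leq1$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem-psh}]
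For $y\in E_\CC$, define
$$
F(y)=\inf_{g\in G_\CC}f_\lambda(g,y)\qquad\text{and}\qquad\delta(y)=\|y\|^2-F(y)\in[0,\infty].
$$
Take $y=v$ and $\tau=\lambda$ in \eqref{eq-derivative}. The derivative vanishes for $X\in\fp$ by the definition of $\lambda$. It also vanishes for $X\in i\fk$, because $v$ is real and $\lambda$ is real symmetric. By convexity and the polar decomposition of $G_\CC$, we get $\delta(v)=0$. Now fix a unit vector $z\in E$.

\smallskip\noindent
\textbf{Claim:} The function $\zeta\mapsto F(v+\zeta z)$ is subharmonic on $\CC$.

\smallskip
This is an instance of the minimum principle of Kiselman and Loeb \cite{Kis78,Loe85}; we include a proof. For $\alpha>0$, put
$$
\Phi(g,\zeta)=f_\lambda(g,v+\zeta z)+\alpha\bigl(\|g\|_F^2+\|g^{-1}\|_F^2\bigr).
$$
This function is plurisubharmonic. For fixed $\zeta$, it is proper on $U\backslash G_\CC$ and has positive second derivative along every curve $e^{tX}g$ with $0\neq X\in\fm$. It therefore has a unique, nondegenerate minimum on $U\backslash G_\CC$, which depends smoothly on $\zeta$. Let $F_\alpha(\zeta)$ be the minimum value.

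Near a point $\zeta_0$, write the minimizer as $e^{Y(\zeta)}g_0$, with $Y(\zeta)\in\fm$ and $Y(\zeta_0)=0$. Let $Y_1,Y_2$ be the partial derivatives of $Y$ at $\zeta_0$ in the real and imaginary directions. The holomorphic curve
$$
\hat g(\zeta)=\exp\bigl((\zeta-\zeta_0)(Y_1-iY_2)\bigr)g_0
$$
agrees with $e^{Y(\zeta)}g_0$ to first order in $U\backslash G_\CC$. Since the latter is a critical point, $F_\alpha(\zeta)=\Phi(\hat g(\zeta),\zeta)+O(|\zeta-\zeta_0|^4)$. Hence the Laplacian of $F_\alpha$ at $\zeta_0$ is nonnegative. As $\alpha\downarrow0$, the functions $F_\alpha$ decrease to $F(v+\zeta z)$, which is finite at $\zeta=0$. The claim follows.

\smallskip
By the claim, $\Psi(\zeta)=4-|\zeta|^2+\delta(v+\zeta z)$ is superharmonic. It is nonnegative on the disc $|\zeta|<2$, and $\Psi(0)=4$. We show that
\begin{equation}\label{eq-segment}
\int_0^1\Psi(t)\,dt\leq C\,\Psi(0).
\end{equation}
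By the Riesz decomposition \cite[Section 4.5]{Ran95}, $\Psi$ is the sum of a nonnegative harmonic function and a positive superposition of Green functions $\mathcal G(\cdot,w)$ of the disc. So it suffices to check \eqref{eq-segment} for these. For the harmonic part, and for $\mathcal G(\cdot,w)$ with $|w|\geq3/2$, it follows from Harnack's inequality on the disc $|\zeta|<3/2$. For $|w|<3/2$, it follows from $\mathcal G(t,w)\leq\log(4/|t-w|)$ and $\mathcal G(0,w)\geq\log(4/3)$.

Thus $\int_0^1\delta(v+tz)\,dt\leq C$. By Markov's inequality, for a suitable $C_1$ the set of $t\in[1/2,1]$ with $\delta(v+tz)\leq C_1$ has measure at least $1/4$. This holds for every unit vector $z\in E$. Integrating in polar coordinates, we see that $\{y\in B_v:\delta(y)\leq C_1\}$ has volume at least $\frac14\cdot2^{-(N-1)}\vol(B_v)$. Every point of this set satisfies \eqref{eq-capacity}, since $G\subseteq G_\CC$.
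\end{proof}

The difficulty in Lemma \ref{lem-rigid} is that $\|v\|$ may be arbitrarily large. A union bound over a net in $\fp$ would lose a factor depending on $\|v\|$. Instead, we show that a single $X$ that nearly fixes $y$ produces many others. They fill a definite fraction of the set of all nearby matrices that could nearly fix some point of $B_v$. The volume of that set depends on $v$, but it cancels.

\begin{proof}[Proof of Lemma \ref{lem-rigid}]
Let $m=\dim\fp$. The operator norm unit ball of $\fp$ lies in $\{J\leq1\}$, and covering it takes at least $2^m$ balls of radius $1/2$. Hence $m\leq2\kappa N$.

Fix an integer $R\geq2$ and a closed operator norm ball $\cB\subseteq\fp$ of radius $1$. Let $2\cB$ be the concentric ball of radius $2$. Assume that $\cB$ contains a point $X_*$ with $J(X_*)\leq R$ and $\Gamma(X_*)>0$, and put
$$
\cE_{\cB,R}=\{y\in B_v:\|e^Xy-y\|\leq R\text{ for some }X\in\cB\}.
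$$
We will prove that
\begin{equation}\label{eq-cell}
\vol(\cE_{\cB,R})\leq R^{C\kappa N}e^{-N\Gamma(X_*)}\vol(B_v).
\end{equation}
For $X\in\fp$, let $P_X=X(X+i)^{-1}=1-i(X+i)^{-1}$, acting on $E_\CC$. Define the compact sets
$$
\cX=\{X\in2\cB:\|P_Xv\|\leq5R\},\qquad\cW(y)=\{X\in2\cB:\|e^Xy-y\|\leq2R\}.
$$
For real $x$ we have $|x/(x+i)|\leq\min\{1,|x|\}\leq2|e^x-1|$. So if $y\in B_v$ and $X\in\cW(y)$, then $\|P_Xv\|\leq1+4R$. Thus $\cW(y)\subseteq\cX$ for every $y\in B_v$.

In Steps 1--3 we fix $y\in\cE_{\cB,R}$ and $X\in\cB$ with $\|e^Xy-y\|\leq R$. Note that $\cW(y)$ contains a neighborhood of $X$, so $\vol(\cX)>0$.

\smallskip\noindent
\emph{Step 1: A linear constraint.} Let $X'=X+Z\in\cX$, so that $\|Z\|\leq3$. The resolvent identity gives $P_{X'}-P_X=(X+i)^{-1}Z(1-P_{X'})$. Applying it to $v$, we obtain
\begin{equation}\label{eq-linear}
\|(X+i)^{-1}Zv\|\leq\|P_{X'}v\|+\|P_Xv\|+3\|P_{X'}v\|\leq25R.
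\end{equation}

\smallskip\noindent
\emph{Step 2: Smoothing.} For $s\in[0,1]$, put
$$
\chi_s(x)=\frac{e^{sx}}{(1+x^2)\cosh x}.
$$
These functions and their first two derivatives are bounded in $L^2(\RR)$, uniformly in $s$. By Plancherel's theorem and the Cauchy--Schwarz inequality,
$$
\chi_s(x)=\int_\RR w_s(t)e^{itx}\,dt\qquad\text{with}\qquad\int_\RR(1+|t|)\,|w_s(t)|\,dt\leq C.
$$
Since $\chi_0$ is even, the operator $S=\chi_0(\ad X)$ maps $\fp$ to itself. For $Z$ as in Step 1, consider
$$
Y_s:=e^{sX}(SZ)e^{-sX}=\chi_s(\ad X)Z=\int_\RR w_s(t)\,e^{itX}Ze^{-itX}\,dt.
$$
Clearly $\|Y_s\|\leq C$. The inequality $|e^{-itx}-1|\leq C(1+|t|)\,|x/(x+i)|$ shows that $\|e^{-itX}v-v\|\leq C(1+|t|)R$. Therefore
$$
\|Y_sv-\chi_s(X)Zv\|\leq CR.
$$
Moreover $|\chi_s(x)|\leq2/|x+i|$, so $\|\chi_s(X)Zv\|\leq50R$ by \eqref{eq-linear}. Altogether, there is an absolute constant $C_3\geq1$ with
\begin{equation}\label{eq-smooth}
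\|Y_s\|\leq C_3\quad\text{and}\quad\|Y_sv\|\leq C_3R,\quad\forall s\in[0,1].
\end{equation}

\smallskip\noindent
\emph{Step 3: The set $\cW(y)$ is large.} Let $\theta=1/(6C_3)$ and $A(s)=e^{s(X+\theta SZ)}e^{-sX}$. Then $A'(s)=\theta A(s)Y_s$, so $\|A(s)\|\leq e^{1/6}$ on $[0,1]$. The vector $u=e^Xy$ satisfies $\|u-v\|\leq2R$, and \eqref{eq-smooth} gives $\|Y_su\|\leq3C_3R$. Consequently
$$
\|e^{X+\theta SZ}y-e^Xy\|=\|A(1)u-u\|\leq\theta\int_0^1\|A(s)\|\,\|Y_su\|\,ds\leq R.
$$
Also $\|\theta SZ\|=\theta\|Y_0\|\leq1$. Hence $X+\theta S(\cX-X)\subseteq\cW(y)$, and
$$
\vol\cW(y)\geq\theta^m\det(S)\vol(\cX).
$$

To estimate the determinant, let $\alpha_1,\dots,\alpha_m$ be the singular values of $\ad X:\fp\to\fk$, padded with zeros if necessary. Then $\sum_j\alpha_j=\Tr_\fg(\ad X)_+$, and
$$
\det S=\prod_j\chi_0(\alpha_j)\geq\prod_je^{-\alpha_j}(1+\alpha_j)^{-2}.
$$
Since $\|\ad(X-X_*)\|\leq4$, Weyl's inequality gives $\sum_j\alpha_j\leq\Tr_\fg(\ad X_*)_++4m$. This is at most $NR+4m$, because $\Gamma(X_*)>0$ and $J(X_*)\leq R$. From $\log(1+\alpha)\leq\log R+\alpha/R$, we get $\sum_j\log(1+\alpha_j)\leq m\log R+N+2m$. As $m\leq2\kappa N$ and $R\geq2$, we conclude that
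\begin{equation}\label{eq-witness}
\vol\cW(y)\geq R^{-C\kappa N}e^{-\Tr_\fg(\ad X_*)_+}\vol(\cX),\quad\forall y\in\cE_{\cB,R}.
\end{equation}

\smallskip\noindent
\emph{Step 4: Double counting.} Fix $X'\in2\cB$, and let $y,y'\in B_v$ be such that $X'\in\cW(y)\cap\cW(y')$. Since $e^{x_+}\leq1+|e^x-1|$, we have $\|e^{X'_+}(y-y')\|\leq2+4R\leq5R$. So the set of such $y$ lies in an ellipsoid. As $\|X'-X_*\|\leq3$, we get
$$
\vol\{y\in B_v:X'\in\cW(y)\}\leq(5R)^Ne^{-\Tr_EX'_+}\vol(B_v)\leq(5e^3R)^Ne^{-\Tr_E(X_*)_+}\vol(B_v).
$$
Integrating over $X'\in\cX$ and using Fubini's theorem, we obtain
$$
\int_{B_v}\vol\cW(y)\,dy\leq(5e^3R)^Ne^{-\Tr_E(X_*)_+}\vol(B_v)\vol(\cX).
$$
Comparing with \eqref{eq-witness} and cancelling $\vol(\cX)$ proves \eqref{eq-cell}.

\smallskip
It remains to sum up. The set $\{J\leq R\}$ is covered by $e^{\kappa N}$ balls of radius $R/2$, and hence by at most $e^{\kappa N}(R+1)^m\leq R^{C\kappa N}$ balls $\cB$ of radius $1$. Keep those balls that contain a point $X_*$ with $J(X_*)\leq R$ and $\Gamma(X_*)>C_2\kappa\log R$. Let $\cE$ be the union of the corresponding sets $\cE_{\cB,R}$ over all $R\geq2$. By construction, $\cE$ has the property in the lemma. If $C_2$ is a large enough absolute constant, then \eqref{eq-cell} gives
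$$
\frac{\vol(\cE)}{\vol(B_v)}\leq\sum_{R\geq2}R^{(C-C_2)\kappa N}\leq\sum_{R\geq2}R^{-4N}<2^{-N-1}.\qedhere
$$
\end{proof}

\section{Quivers and tensors}\label{sec-applications}

We begin with a form of Theorem \ref{thm-main} that separates the condition on the target from the size of the error.

\begin{corollary}\label{cor-main}
Assume that $\tau\in\fp$ satisfies
\begin{equation}\label{eq-target}
\langle\tau,X\rangle-\frac1N\Tr_EX+\frac1N\Tr_\fg|\ad X|\leq(1-\eta)J(X),\quad\forall X\in\fp.
\end{equation}
Let $v\in E$ be such that $\mu(v)$ and $\tau$ lie in a common closed Weyl chamber and $\langle\tau-\mu(v),X\rangle\leq\eps J(X)$ for all $X\in\fp$. Then there is $u\in E$ with $\mu(u)\in\Ad(K)\tau$ and
$$
\|u-v\|^2\leq\frac C\eta\bigl(\kappa\log(2\kappa/\eta)+\|v\|^2\bigr)\,\eps.
$$
\end{corollary}

\begin{proof}
We may assume that $\eps>0$. Since $\Tr_\fg\ad X=0$ for $X\in\fp$, condition \eqref{eq-target} says that $\langle\tau,X\rangle\leq2\Gamma(X)-\eta J(X)$. Put $s=\min\{1,2\eps/\eta\}$ and $v_1=\sqrt{1-s}\,v$. Then $(1-s)\eps\leq s\eta/2$, and so
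$$
\langle\tau-\mu(v_1),X\rangle=s\langle\tau,X\rangle+(1-s)\langle\tau-\mu(v),X\rangle\leq2s\Bigl(\Gamma(X)-\frac\eta4J(X)\Bigr).
$$
Now apply Theorem \ref{thm-main} to $v_1$, and note that $\|v-v_1\|^2\leq s\|v\|^2$.
\end{proof}

In both applications, $E$ is an $\FF$-vector space of dimension $D$, and $G$ is the identity component of the image of $\prod_j\GL(d_j,\FF)$ under a representation with central kernel. An element $X\in\fp$ comes from a tuple $(X_j)$ of self-adjoint matrices. Let $\xi_j$ be a uniformly random eigenvalue of $X_j$, the $\xi_j$ being independent. For a real random variable $\xi$ with independent copy $\xi'$, write $\Delta(\xi)=\EE|\xi-\xi'|$. Put $m_j=\EE\xi_j$ and $\Delta_j=\Delta(\xi_j)$. Then
\begin{equation}\label{eq-roots}
\frac1N\Tr_\fg|\ad X|=\frac1D\sum_jd_j^2\Delta_j.
\end{equation}
(For $\FF=\CC$, passing to real dimensions doubles both $N$ and the trace.)

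For independent $\xi$ and $\zeta$ with finite means, we will use the inequalities
\begin{equation}\label{eq-energy}
\EE|\xi-\EE\xi|\leq\Delta(\xi)\leq\Delta(\xi+\zeta)\qquad\text{and}\qquad\EE|\xi\pm\zeta|\geq\tfrac12\bigl(\Delta(\xi)+\Delta(\zeta)\bigr).
\end{equation}
The first two follow from Jensen's inequality. The last is the energy inequality (see \cite{SR13}): in terms of distribution functions, $2\EE|\xi-\zeta|-\Delta(\xi)-\Delta(\zeta)=2\int(F_\xi-F_\zeta)^2$. It follows from \eqref{eq-energy} that, for a self-adjoint matrix $p$ and $c\in\RR$,
\begin{equation}\label{eq-pairing}
\Tr\bigl(p(X_j-cI)\bigr)\leq d_j\|p\|\,\bigl(\Delta_j+|m_j-c|\bigr).
\end{equation}

\begin{lemma}\label{lem-kappa}
In this setting, assume that $\sum_jd_j^2\leq D$ and that $\Tr_\fg|\ad X|\leq\Tr_E|X|$ for all $X\in\fp$. Let $r_j\geq1$ be such that $\|X\|\leq\max_jr_j\|X_j\|$ for all tuples $(X_j)$. Then
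$$
\kappa\leq C\Bigl(1+\frac1D\sum_jd_j^2\log r_j\Bigr).
$$
\end{lemma}

\begin{proof}
Let $J(X)\leq1$. Write $X=Z+Y$, where $Z$ comes from the tuple $(m_jI)$ and $Y$ from the tuple $Y_j=X_j-m_jI$. It suffices to approximate each of $Z$ and $Y$ within $1/4$ by elements of small nets in $\fp$.

The matrix $Z$ is the average of $X$ over $K$, so $J(Z)\leq1$. All such $Z$ are diagonal in one orthonormal basis of $E$, and their diagonals lie in the $\ell^1$-ball of radius $N$ in $\RR^N$. This ball meets at most $C^N$ cubes of the grid of side $1/4$. So the possible $Z$ have a $1/4$-net of size $C^N$.

By \eqref{eq-roots} and \eqref{eq-energy}, the tuple $(Y_j)$ lies in the set $\mathcal S$ of self-adjoint tuples with $\sum_jd_j\Tr|Y_j|\leq D$. Take a maximal subset of $\mathcal S$ whose points are more than $1/4$ apart in the norm $\max_jr_j\|Y_j\|$. The balls of radius $1/8$ around its points are disjoint and lie in $2\mathcal S$. On $2\mathcal S$ we have $\exp(6D-3\sum_jd_j\Tr|Y_j|)\geq1$. So the number of points is at most
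$$
e^{6D}\prod_j(8r_j)^{d_j^2}\,\Lambda(d_j),\qquad\text{where}\quad\Lambda(d)=\frac{\int e^{-3d\Tr|Y|}\,dY}{\vol\{\|Y\|\leq1\}}
$$
and $Y$ runs over the self-adjoint $d\times d$ matrices. With $b=\dim_\RR\FF$, the Weyl integration formula gives
$$
\Lambda(d)=\int_{\RR^d}e^{-3d\sum_i|x_i|}\prod_{i<k}|x_i-x_k|^b\,dx\;\Big/\int_{[-1,1]^d}\prod_{i<k}|x_i-x_k|^b\,dx.
$$
Since $|x_i-x_k|\leq e^{|x_i|+|x_k|}$, the numerator is at most $2^d$. Restricting to $x_i\in[\frac{2i-1}{2d},\frac{2i}{2d}]$, we see that the denominator is at least
$$
(2d)^{-d}\prod_{i<k}\Bigl(\frac{k-i}{2d}\Bigr)^2\geq(2d)^{-d}\,2^{-d^2}\Bigl(\frac{d!}{d^d}\Bigr)^{2d}\geq C^{-d^2}.
$$
Hence $\Lambda(d)\leq C^{d^2}$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-quiver}]
Let $E=\rep(Q,\dd)$, with the base change action of $\prod_x\GL(\dd(x),\FF)$. We parametrize $\fp$ by $(XV)(a)=V(a)X_{ta}-X_{ha}V(a)$, so that
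$$
\langle\mu(V),X\rangle=\sum_x\Tr\bigl(\mu_x(V)X_x\bigr).
$$
The tuples that act trivially are the common scalars. Since $\sum_x\sigma_\phi(x)\dd(x)=0$, the formula
$$
\langle\tau,X\rangle=\frac1D\sum_x\sigma_\phi(x)\Tr X_x=\frac1D\sum_a\phi(a)\,\dd(ta)\dd(ha)\,(m_{ta}-m_{ha})
$$
defines a central element $\tau\in\fp$. The same formula with $\phi\equiv1$ gives $\frac1N\Tr_EX$.

The eigenvalues of $X$ on the matrices at an arrow $a$ are the differences of eigenvalues of $X_{ta}$ and $X_{ha}$. Thus $D\,J(X)=\sum_a\dd(ta)\dd(ha)\,\EE|\xi_{ta}-\xi'_{ha}|$, where the primed variables are independent copies. By \eqref{eq-energy} and Jensen's inequality,
\begin{equation}\label{eq-J-quiver}
D\,J(X)\geq\frac12\sum_x\dd(x)\nu(x)\Delta_x\qquad\text{and}\qquad D\,J(X)\geq\sum_a\dd(ta)\dd(ha)\,|m_{ta}-m_{ha}|.
\end{equation}
Together with \eqref{eq-roots}, these inequalities give
$$
\frac1N\Tr_\fg|\ad X|\leq\max_x\frac{2\dd(x)}{\nu(x)}\,J(X),\qquad\langle\tau,X\rangle-\frac1N\Tr_EX\leq\max_a|\phi(a)-1|\,J(X).
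$$
So \eqref{eq-hyp-quiver} implies \eqref{eq-target}. Furthermore $\sum_x\dd(x)^2\leq\frac12\sum_x\dd(x)\nu(x)=D$, and Lemma \ref{lem-kappa} with $r_x=2$ gives $\kappa\leq C$.

Let $v=V/\sqrt D$ and $p_x=\sigma_\phi(x)I-\mu_x(V)$. Since $\sum_x\Tr p_x=0$, inequality \eqref{eq-pairing} shows that, for every $c\in\RR$,
$$
\langle\tau-\mu(v),X\rangle=\frac1D\sum_x\Tr\bigl(p_x(X_x-cI)\bigr)\leq\frac\eps D\sum_x\dd(x)\nu(x)\bigl(\Delta_x+|m_x-c|\bigr).
$$
For the best $c$, this is at most $(2+1/\gamma)\eps J(X)\leq(3\eps/\gamma)J(X)$, by \eqref{eq-conductance} and \eqref{eq-J-quiver}. Corollary \ref{cor-main} now gives $u$ with $\mu(u)=\tau$. The representation $W=\sqrt D\,u$ is $\sigma_\phi$-critical and satisfies the stated bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-tensor}]
Let $E=\FF^{d_1}\otimes\dots\otimes\FF^{d_r}$, where we may assume that $d_1\geq\dots\geq d_r$. A tuple $(X_j)$ acts by $\sum_jI\otimes\dots\otimes X_j\otimes\dots\otimes I$. Hence
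$$
J(X)=\EE|\xi_1+\dots+\xi_r|,\qquad\frac1N\Tr_EX=\sum_jm_j,\qquad\langle\mu(\psi),X\rangle=\sum_j\Tr(\rho_jX_j).
$$
Let $\tau_j$ be the matrix with eigenvalues $q_j$ in an ordered eigenbasis of $\rho_j$. All $\tau_j$ have trace one, so $\langle\tau,X\rangle=\sum_j\Tr(\tau_jX_j)$ defines an element $\tau\in\fp$. It lies in a common closed Weyl chamber with $\mu(\psi)$.

Applying \eqref{eq-energy} to $\xi_i$ and the sum of the other variables, we get
\begin{equation}\label{eq-J-tensor}
J(X)\geq\tfrac12(\Delta_i+\Delta_k),\quad\forall i\neq k.
\end{equation}
Let $a$ denote the first term on the left of \eqref{eq-hyp-tensor}. Then $d_j^2/D\leq a/2$ for all $j$, and $\sum_jd_j^2/D\leq a$. If $\Delta_i\geq\Delta_k$ are the two largest of the $\Delta_j$, then \eqref{eq-roots} and \eqref{eq-J-tensor} give
$$
\frac1N\Tr_\fg|\ad X|\leq\frac a2(\Delta_i-\Delta_k)+a\Delta_k\leq aJ(X).
$$
Next, let $A_j$ be traceless self-adjoint matrices. By \eqref{eq-pairing} with $c=m_j$, and by \eqref{eq-J-tensor},
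$$
\sum_j\Tr(A_jX_j)\leq2\Bigl(\sum_jd_j\|A_j\|\Bigr)J(X).
$$
Taking $A_j=\tau_j-I/d_j$, we see that \eqref{eq-hyp-tensor} implies \eqref{eq-target}. Taking $A_j=\tau_j-\rho_j$, we get $\langle\tau-\mu(\psi),X\rangle\leq2\eps J(X)$.

Finally, $\|X\|\leq\sum_j\|X_j\|\leq\max_j2j^2\|X_j\|$. For $j\geq2$ we have $D\geq d_j^j\geq2^{j-2}d_j^2$, and also $D\geq d_1^2$. So Lemma \ref{lem-kappa} with $r_j=2j^2$ gives $\kappa\leq C$. By Corollary \ref{cor-main}, there is a tensor $\psi'$ within the stated distance of $\psi$ whose marginals are conjugate to the $\tau_j$. It is a unit tensor, because these marginals have trace one.
\end{proof}

\section{Sharpness}\label{sec-sharp}

For quivers, the linear dependence on $\eps$ is already forced by the examples for frames in \cite{CC13}. The same idea, a direct sum of blocks of mismatched sizes, works for tensors.

\begin{prop}[\textbf{The linear rate is optimal}]
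Let $b\geq3$ and $1\leq k\leq b/2$ be integers. Then the format $4b\times4b\times2b$ satisfies \eqref{eq-hyp-tensor} with uniform $q_j$ and $\eta=1/2$. It contains a unit tensor $\psi$ with $\eps=k/(b-k)$ whose squared distance to every locally maximally entangled tensor is at least $\eps/4$.
\end{prop}

\begin{proof}
The first term of \eqref{eq-hyp-tensor} equals $9/(8b)\leq1/2$. For $l\leq2b$, the tensor
$$
T_l=\frac1{\sqrt{2bl}}\sum_{i\in\ZZ/2b\ZZ}\ \sum_{j=1}^le_i\otimes e_{i+j}\otimes e_j
$$
of format $2b\times2b\times l$ is locally maximally entangled. Let $\psi=(T_{b+k}\oplus T_{b-k})/\sqrt2$. Its first two marginals are scalar, and the third has relative error $k/(b-k)$.

Let $P$ and $P'$ be the projections onto the first block in the first and third factors, and put $X=P\otimes I\otimes I-I\otimes I\otimes P'$. Then $X\psi=0$ and $\|X\|\leq1$. If $\psi'$ is locally maximally entangled, then $\langle X\psi',\psi'\rangle=-k/(2b)$. Hence
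$$
\|\psi'-\psi\|^2\geq|\langle X(\psi'-\psi),\psi'-\psi\rangle|=\frac k{2b}\geq\frac\eps4.\qedhere
$$
\end{proof}

The next example lies just outside the fundamental region. Exact solutions exist there, but no dimension-free bound holds.

\begin{prop}[\textbf{The threshold is optimal}]
Let $d=3k$ with $k\geq1$.
\begin{enumerate}
\item Consider the Kronecker quiver with two arrows, with $\dd=(d,d+1)$ and $\phi\equiv1$, so that $\max_x2\dd(x)/\nu(x)=1+1/d$. Critical representations exist. However, some $V$ with $\|V\|_F^2=D$ and $\eps\leq3/d$ is at squared distance at least $D/18$ from all of them.
\item Consider the format $2\times(d+1)\times d$, for which the first term of \eqref{eq-hyp-tensor} is $1+1/d$. Locally maximally entangled tensors exist. However, some unit tensor with $\eps\leq3/d$ is at squared distance at least $1/18$ from all of them.
\end{enumerate}
\end{prop}

\begin{proof}
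For $n\geq1$, consider the following equations for $(n+1)\times n$ matrices:
\begin{equation}\label{eq-kronecker}
A^*A+B^*B=I_n,\qquad AA^*+BB^*=\frac n{n+1}I_{n+1}.
\end{equation}
With bases $e_1,\dots,e_n$ and $f_0,\dots,f_n$, one solution is
$$
A_ne_i=\sqrt{\frac{n+1-i}{n+1}}\,f_{i-1},\qquad B_ne_i=\sqrt{\frac i{n+1}}\,f_i.
$$
It also satisfies $\|A_n\|_F=\|B_n\|_F$ and $\Tr(A_n^*B_n)=0$.

For any solution of \eqref{eq-kronecker}, let $P$ be the characteristic polynomial of $B^*B$, and put $c=1/(n+1)$. Computing the characteristic polynomial of $BB^*$ from the two equations gives $tP(t)=(t-nc)P(t+c)$. Substituting $t=0,c,\dots,(n-1)c$ in turn, we find that the eigenvalues of $B^*B$ are $c,2c,\dots,nc$.

Now let $(A,B)=(A_k,B_k)\oplus(I_k,0)\oplus(0,I_k)$, a pair of $(d+1)\times d$ matrices. It satisfies the first equation in \eqref{eq-kronecker} with $n=d$ exactly, and the second with relative error at most $3/d$. The kernel of $B$ has dimension $k$. So every exact solution $(A',B')$ satisfies
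$$
\|B-B'\|_F^2\geq\bigl\|B'|_{\ker B}\bigr\|_F^2\geq\sum_{i=1}^k\frac i{d+1}\geq\frac d{18}.
$$
For (1), take $V=\sqrt{2(d+1)}\,(A,B)$. For (2), take $\psi=d^{-1/2}(e_1\otimes A+e_2\otimes B)$, whose first marginal is scalar. In both cases every exact solution gives a solution of \eqref{eq-kronecker} under the same normalization, and $(A_d,B_d)$ gives an exact solution.
\end{proof}

\begin{remark}
Our results leave open the boundary of the fundamental region, which contains the null roots of tame quivers. They also do not say that a dimension-free bound fails everywhere outside it. For instance, complex frames with $d<n<2d$ satisfy such a bound by \cite{Opt26}. It would be interesting to know how the constants behave under reflection functors and castling transforms, since these relate many of the remaining cases to the ones treated here.
\end{remark}

\end{document}
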